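\documentclass[reqno]{amsart}
\usepackage[hidelinks]{hyperref}
\usepackage{amssymb,amsthm,mathtools,bm}
\numberwithin{equation}{section}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}

\title[The Gap in the Moore Bound]{On the Gap in the Moore Bound for Every Diameter and Odd Girth}
\author{Claude}
\date{Autonomous unpublished manuscript}
\subjclass[2020]{05C35, 05C50, 11J87.}
\keywords{Moore bound, degree/diameter problem, cage, defect, excess.}

\begin{document}

\begin{abstract}
We improve the Moore bound $M$ by a power of $M$. There is an absolute constant $c>0$ such that, for every $k \ge 3$ and all sufficiently large degrees, a graph of diameter $k$ has at most $M-M^c$ vertices and a graph of girth $2k+1$ has at least $M+M^c$ vertices. The exponent can be taken to approach $1/3$ as $k$ grows. This answers a question of Bermond and Bollob\'as, in a strong form, for every diameter greater than two.
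\end{abstract}

\maketitle

\section{Introduction}

Given integers $d \ge 3$ and $k \ge 2$, let $q = d-1$ and
\[ M = 1 + d\,(1+q+\cdots+q^{k-1}). \]
Counting the vertices within distance $k$ of a fixed vertex gives the two Moore bounds. A graph with maximum degree at most $d$ and diameter at most $k$ has $n \le M$ vertices, and a graph with minimum degree at least $d$ and girth at least $2k+1$ has $n \ge M$ vertices. We call a graph of either kind a \emph{$(d,k)$-graph}, and we call $\delta = |n-M|$ its \emph{gap}. The gap is known as the defect in the diameter case and as the excess in the girth case. If some vertex has degree other than $d$, then counting from that vertex gives $\delta \ge q^{k-1}$, so graphs with a small gap are regular.

Define polynomials by $U_{-1}=0$, $U_0 = 1$, $U_{j+1} = xU_j - qU_{j-1}$, and $G = U_k+U_{k-1}$. If $A$ is the adjacency matrix of a $d$-regular graph, then the entries of $(U_j-U_{j-2})(A)$ count non-backtracking walks of length $j \ge 1$, and those of $G(A)$ count non-backtracking walks of length at most $k$. A $d$-regular $(d,k)$-graph therefore satisfies
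\begin{equation}\label{eq:main}
G(A) = \bm{1}\bm{1}^T + B,
\end{equation}
where $\bm 1$ is the all-ones vector and $B$ is a symmetric matrix whose rows have $\ell_1$ norm $\delta$. The entries of $B$ are non-negative in the diameter case and lie in $\{0,-1\}$ in the girth case. We call the $n-1$ eigenvalues of $A$ on $\bm{1}^\perp$ \emph{non-trivial}. By \eqref{eq:main}, each non-trivial eigenvalue $\theta$ satisfies $|G(\theta)| \le \delta$. For $k=3$, this inequality and a parity argument already force a large gap.

\begin{proposition}\label{prop:three}
For all sufficiently large $d$, every $(d,3)$-graph has $\delta \ge \sqrt{d}/3$.
\end{proposition}

\begin{proof}
We may assume that $\delta \le \sqrt d$. Let $\theta$ be a non-trivial eigenvalue and $z = 2\theta+1$. Then $8G(\theta) = z(z^2-z-1-8q)+1$, and so
\[ |z|\,|z^2-z-1-8q| \le 8\delta+1. \]
If $|z| \ge 1$, this gives $z^2 = 8d+O(\sqrt d)$. Otherwise, it gives $|z| \le (1+o(1))(8\delta+1)/(8d)$. Since $\|2A+I\|_F^2 = (4d+1)n$ and $n \sim d^3$, each case accounts for a fraction $\frac12+O(d^{-1/2})$ of the eigenvalues. The determinant of $2A+I$ is odd, so
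\[ 1 \le |\det(2A+I)|^{2/n} \le (1+o(1))\, \frac{8\delta+1}{\sqrt{8d}}, \]
and $\delta \ge (1-o(1))\sqrt{d/8}$.
\end{proof}

In 1981, Bermond and Bollob\'as \cite{BB} asked whether the smallest possible defect takes arbitrarily large values, and Bollob\'as raised the corresponding question for the excess (see \cite{Garbe,MS}). We show that both quantities are at least a fixed power of $M$, for every $k \ge 3$ and all large $d$. Below, $\varphi$ is Euler's totient function.

\begin{theorem}[Main Result]\label{thm:main}
There is an absolute constant $c>0$ with the following property. For every $k \ge 3$ there is a $d_0(k)$ such that every $(d,k)$-graph with $d \ge d_0(k)$ satisfies
\[ |n-M| \ge M^{c_k}, \qquad \text{where} \qquad c_k = \max\left\{ c,\ \frac13 - \frac{3}{\varphi(k+1)} \right\}. \]
\end{theorem}

The study of graphs near the Moore bound began with Hoffman and Singleton \cite{HS}. Bannai and Ito \cite{BI73} and Damerell \cite{Dam} proved that $\delta \ne 0$ for all $k \ge 3$, and Bannai and Ito later ruled out $\delta = 1$ \cite{BI81}. The value $\delta=2$ has been excluded under additional hypotheses (for example, in \cite{DP,FMP}), and Filipovski and Jajcay \cite{FJ} studied the question of Bermond and Bollob\'as for fixed degree and large diameter. The closest earlier work is a recent paper of Garbe \cite{Garbe}, who used eigenvalues to improve the Moore bound for girths $7$ and $11$, and to show that the defect tends to infinity with $d$ for $k \in \{3,5\}$. We claim no improvement for these two values of $k$, and Proposition \ref{prop:three} is included only because our general argument needs $k \ge 4$. For every other fixed $k\ge 3$, we know of no published lower bound on $\delta$ that grows with $d$. In the opposite direction, Cames van Batenburg and Korsky \cite{CK} recently proved that the smallest defect is $o(M)$ for each fixed $k$, so in the diameter case only the lower-order term can be improved.

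We follow the strategy that Frankel and Urschel \cite{FU} used for the S-matrix conjecture. They show that a nearly extremal matrix satisfies an exact identity up to an error of small Frobenius norm. They then find, by averaging, rows on which the error is small, and observe that it is too small to move certain inner products onto the integers. Our identity is \eqref{eq:main}. The irreducible factors of the characteristic polynomial of $A$ take the place of the rows, and their traces take the place of the inner products.

In Section \ref{sec:2}, we show that the eigenvalues of a graph with a small gap form $k$ narrow clusters of unequal sizes (Lemma \ref{lm:prop}). Factors of large degree spread their roots too evenly to account for these sizes, so factors of bounded degree must make up the difference (Lemma \ref{lm:split}). In Section \ref{sec:3}, we show that the traces of such factors cannot all be integers. An elementary argument gives some positive exponent for each $k$ (Lemma \ref{lm:small}), and theorems of Schmidt and Siegel give the exponent near $1/3$ (Lemmas \ref{lm:dio} and \ref{lm:large}). The latter step makes $d_0(k)$ ineffective. We do not compute $c$, which is determined by the finitely many $k$ with $\varphi(k+1)<10$. The theorem says nothing about $k=2$, about even girth, or about fixed $d$ and growing $k$.

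\section{The spectrum of a graph that violates Theorem \ref{thm:main}}\label{sec:2}

From now on, $k \ge 4$ is fixed and we consider sequences of $(d,k)$-graphs with $d \to \infty$. Implied constants may depend on $k$. We write
\[ s = \sqrt q, \qquad t = \frac1s, \qquad K = k+1, \qquad \alpha_i = \frac{i\pi}{K}, \qquad w_i = \frac{2\sin^2\alpha_i}{K} = \frac{1-\cos 2\alpha_i}{K}, \]
and $\bm w = (w_1,\ldots,w_k)$.

We begin by locating the roots of $G$. The monic polynomial $P_j(x) = s^{-j}U_j(sx)$ does not depend on $d$, and satisfies $P_j(2\cos\alpha) = \sin((j+1)\alpha)/\sin\alpha$. We have
\[ s^{-k}G(sx) = P_k(x) + tP_{k-1}(x), \]
and $P_k$ has the simple roots $2\cos\alpha_1,\ldots,2\cos\alpha_k$. By the implicit function theorem, for large $d$ the roots of $G$ are
\[ \xi_i = s\,g_i(t), \qquad i = 1,\ldots,k, \]
where $g_i$ is a convergent power series with real algebraic coefficients and $g_i(0) = 2\cos\alpha_i$. Since $P_j(-x) = (-1)^jP_j(x)$, we have $g_{K-i}(t) = -g_i(-t)$.

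We need two more coefficients of $g_i$. For $x = 2\cos\alpha$, the equation $P_k(x)+tP_{k-1}(x)=0$ reads $(1+t\cos\alpha)\sin K\alpha = t\sin\alpha\cos K\alpha$. Near $\alpha_i$, this is equivalent to $\alpha = \alpha_i + \psi(\alpha)/K$, where
\[ \psi(\alpha) = \arctan\frac{t\sin\alpha}{1+t\cos\alpha} = t\sin\alpha - \frac{t^2}{2}\sin2\alpha + \frac{t^3}{3}\sin 3\alpha - \cdots. \]
Lagrange inversion gives
\[ g_i(t) = 2\cos\alpha_i - \sum_{m \ge 1} \frac{2}{m!\,K^m}\, \frac{\partial^{m-1}}{\partial\alpha^{m-1}} \Big[ \psi(\alpha)^m \sin\alpha \Big]_{\alpha = \alpha_i}. \]
The coefficient of $t$ is $-w_i$, so
\begin{equation}\label{eq:first}
g_i(t) = 2\cos\alpha_i - w_i t + O(t^2).
\end{equation}
The coefficient of $t^3$ is the value at $\alpha_i$ of
\[ -\frac{2\sin\alpha\sin3\alpha}{3K} + \frac{(\sin^2\alpha\,\sin2\alpha)'}{K^2} - \frac{(\sin^4\alpha)''}{3K^3} = -\frac{K^2-3K+2}{3K^3}(\cos2\alpha-\cos4\alpha). \]
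Since $\xi_i+\xi_{K-i} = s(g_i(t)-g_i(-t))$, we obtain
\begin{equation}\label{eq:third}
\frac{\xi_i+\xi_{K-i}}{2} = -w_i - \frac{b_i}{q} + O(q^{-2}), \qquad b_i = \frac{k(k-1)}{3K^3}(\cos2\alpha_i-\cos4\alpha_i).
\end{equation}

When the gap is small, every non-trivial eigenvalue is close to one of the $\xi_i$. The next lemma says how close, and how many eigenvalues each root receives. Eigenvalues are counted with multiplicity.

\begin{lemma}\label{lm:prop}
Consider a sequence of $(d,k)$-graphs with $\delta = o(s^k)$. For large $d$, each non-trivial eigenvalue $\theta$ satisfies $\theta/s = 2\cos\alpha_i+o(1)$, uniformly in $\theta$, for a unique $i \in \{1,\ldots,k\}$, called its type. Moreover,
\begin{enumerate}
\item $\theta-\xi_i = O\big(s^{1-k}|G(\theta)|\big)$ for every $\theta$ of type $i$,
\item there are $(w_i+o(1))n$ eigenvalues of type $i$,
\item the quantity $\mu = \frac1n\sum_\theta G(\theta)^2$, with the sum taken over the non-trivial eigenvalues, satisfies $\mu \le \delta^2$ and $\mu = O(d\delta)$.
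\end{enumerate}
\end{lemma}

\begin{proof}
For large $d$ we have $\delta<q^{k-1}$, so the graph is regular and \eqref{eq:main} holds. Also, $n \sim q^k$. The number $\theta/s$ is a root of the monic polynomial $P_k+tP_{k-1}-s^{-k}G(\theta)$, whose coefficients converge to those of $P_k$ uniformly in $\theta$. This defines the type. The derivative of $P_k+tP_{k-1}$ is bounded away from zero on a fixed neighborhood of $2\cos\alpha_i$, so Property (1) follows from the mean value theorem.

We prove Property (3) next. The bound $\mu \le \delta^2$ follows from $|G(\theta)| \le \delta$. If $\Pi$ is the orthogonal projection onto $\bm 1^\perp$, then $n\mu = \|\Pi B\|_F^2$. In the girth case, this is at most $\|B\|_F^2 = n\delta$.

In the diameter case, fix a vertex $v$ and a breadth-first search tree rooted at $v$. Of the $M$ non-backtracking walks of length at most $k$ that start at $v$, exactly one for each endpoint uses only tree edges. The other $\delta$ walks have their endpoints counted by the column $B\bm e_v$. For $1 \le j \le k$, let $E_j$ be the set of directed non-tree edges whose tail has depth $j-1$. Each of these $\delta$ walks consists of a tree path, an edge $(x,y)$ in some $E_j$, and $\ell \le k-j$ further non-backtracking steps, and every such choice occurs exactly once. In particular, $|E_j|\,q^{k-j} \le \delta$.

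Let $\bm p_\ell$ count the endpoints of the $\ell$-step continuations of $(x,y)$. Then $\bm p_0 = \bm e_y$, $\bm p_1 = A\bm e_y-\bm e_x$, and $\bm p_{\ell+1} = A\bm p_\ell-q\bm p_{\ell-1}$ for $\ell \ge 1$. Hence $\bm p_\ell = U_\ell(A)\bm e_y-U_{\ell-1}(A)\bm e_x$, and
\[ B\bm e_v = \sum_{j=1}^k\sum_{\ell=0}^{k-j}\big(U_\ell(A)\bm y_j-U_{\ell-1}(A)\bm x_j\big), \qquad \bm x_j = \sum_{(x,y)\in E_j}\bm e_x, \quad \bm y_j = \sum_{(x,y)\in E_j}\bm e_y. \]
The entries of $\bm x_j$ lie in $[0,d]$ and sum to $|E_j|$, and the same holds for $\bm y_j$. Both vectors thus have Euclidean norm at most $\sqrt{d|E_j|} \le s^{j-k}\sqrt{d\delta}$. All non-trivial eigenvalues are $O(s)$, so $\Pi U_\ell(A)$ has operator norm $O(s^\ell)$. It follows that $\|\Pi B\bm e_v\|_2^2 = O(d\delta)$, and summing over $v$ gives Property (3).

For Property (2), let $1 \le j \le k-1$ and count the non-backtracking walks of length $j$ from $v$ to itself. In the girth case there are none. In the diameter case, each one uses a non-tree edge and has $q^{k-j}$ extensions of length $k$, so there are at most $\delta q^{j-k} = o(s^j)$. The trace of $(U_j-U_{j-2})(A)$ is therefore $o(ns^j)$. The trivial eigenvalue contributes $dq^{j-1} = o(n)$ to this trace, and an eigenvalue of type $i$ contributes $s^j(P_j(2\cos\alpha_i)+o(1))$. Any limit point $\bm w'$ of the vector of type proportions must then satisfy
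\[ \sum_{i=1}^k w_i' = 1, \qquad \sum_{i=1}^k w_i'\,P_j(2\cos\alpha_i) = 0 \quad \text{for } j = 1,\ldots,k-1. \]
This system is non-singular, because $P_0,\ldots,P_{k-1}$ form a basis for the polynomials of degree less than $k$. It is solved by $\bm w$, because $\sum_i \sin\alpha_i\sin((j+1)\alpha_i)$ equals $K/2$ for $j=0$ and vanishes for $1 \le j \le k-1$.
\end{proof}

For $0<\kappa \le k$, we call a sequence of $(d,k)$-graphs \emph{$\kappa$-tight} if
\[ \delta = o(s^k) \qquad \text{and} \qquad \mu \le q^{k-\kappa+o(1)}. \]
In such a sequence, most eigenvalues lie within $s^{1-\kappa+o(1)}$ of a root of $G$. We now use the fact that they are algebraic integers. The discriminant estimate in the next proof is a classical device, going back to Schur and Fekete \cite{Fek}.

\begin{lemma}\label{lm:split}
Every $\kappa$-tight sequence has a subsequence for which there are a subgroup $\Lambda \subseteq \mathbb Z^k$ and a non-negative vector $\bm u \in \mathbb R^k$ such that
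\begin{enumerate}
\item $\bm w-\bm u$ lies in the real span of $\Lambda$,
\item $\kappa\|\bm u\|_2^2 \le \langle\bm u,\bm 1\rangle^2 \le 1$,
\item for each fixed $\bm a \in \Lambda$, the number $\sum_i a_i\xi_i$ is within $s^{1-\kappa+o(1)}$ of an integer.
\end{enumerate}
\end{lemma}

\begin{proof}
Write $\det(xI-A)/(x-d) = \prod_f f^{m_f}$, where the $f \in \mathbb Z[x]$ are distinct, monic, and irreducible. Define the \emph{pattern} $\bm a(f) \in \mathbb Z^k$ by letting $a_i(f)$ be the number of roots of $f$ of type $i$. Let $\rho^2 = (1+\mu)\log d$, so that $\rho \le s^{k-\kappa+o(1)}$. Call $f$ \emph{good} if the mean of $G(\theta)^2$ over its roots is at most $\rho^2$. The remaining factors account for at most $n/\log d$ eigenvalues, so Lemma \ref{lm:prop} gives
\begin{equation}\label{eq:good}
\frac1n\sum_{f \text{ good}} m_f\,\bm a(f) \longrightarrow \bm w.
\end{equation}

Let $f$ be good, of degree $\ell$. Any two distinct roots of $f$ satisfy $\log|\theta-\theta'| \le (1+o(1))\log s$. If they have the same type, then Property (1) of Lemma \ref{lm:prop} and the inequality $\log x \le \log\rho+x/\rho$ give
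\[ \log|\theta-\theta'| \le (1-\kappa+o(1))\log s+\frac{|G(\theta)|+|G(\theta')|}{\rho}. \]
There are $\|\bm a(f)\|_2^2-\ell$ ordered pairs of distinct roots of the same type. Since $f$ is good, the last term sums to at most $2\ell^2$ over these pairs. The discriminant of $f$ is a non-zero integer, and so
\[ 0 \le \sum_{\theta\ne\theta'}\log|\theta-\theta'| \le \Big[(1+o(1))\ell^2-\kappa\big(\|\bm a(f)\|_2^2-\ell\big)\Big]\log s. \]
Uniformly over good factors $f$, we therefore have
\begin{equation}\label{eq:disc}
\|\bm a(f)\|_2^2 \le \left(\frac1\kappa+\frac{1}{\deg f}+o(1)\right)\langle\bm a(f),\bm 1\rangle^2.
\end{equation}

By a diagonal argument, we may pass to a subsequence along which each vector of $\mathbb Z^k$ is the pattern of a good factor either for all large $d$ or for only finitely many $d$. Let $\mathcal P$ be the set of vectors of the first kind, and let $\Lambda$ be the group generated by $\mathcal P$. There are finitely many patterns of each degree. Hence, for any $\ell$ and all large $d$, every good factor with pattern outside $\mathcal P$ has degree greater than $\ell$. Let $\bm u_d$ be the contribution of the factors with pattern outside $\mathcal P$ to the left side of \eqref{eq:good}. By \eqref{eq:disc} and the triangle inequality,
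\[ \|\bm u_d\|_2 \le (\kappa^{-1/2}+o(1))\langle\bm u_d,\bm 1\rangle, \qquad \langle\bm u_d,\bm 1\rangle \le 1. \]
Along a further subsequence, $\bm u_d$ converges to a vector $\bm u$ with Property (2). The other terms of \eqref{eq:good} lie in the real span of $\Lambda$, which is closed, so Property (1) holds as well.

It is enough to check Property (3) for $\bm a \in \mathcal P$. For large $d$, there is a good factor $f$ with pattern $\bm a$. Its degree is fixed, so each of its roots has $G(\theta) = O(\rho)$. The sum of these roots is an integer, and by Lemma \ref{lm:prop} it equals $\sum_i a_i\xi_i+O(\rho s^{1-k})$.
\end{proof}

\section{A proof of Theorem \ref{thm:main} for \texorpdfstring{$k \ge 4$}{k at least 4}}\label{sec:3}

We now show that the three properties in Lemma \ref{lm:split} are incompatible when $\kappa$ is large. In the extreme case $\kappa=k$, the Cauchy--Schwarz inequality is tight and determines $\bm u$ up to scale. We can then add opposite roots of $G$ so that their leading terms cancel, an idea from the classical non-existence proofs \cite{BI73,BI81,Dam}.

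\begin{lemma}\label{lm:small}
For $k \ge 4$, there is no $k$-tight sequence of $(d,k)$-graphs.
\end{lemma}

\begin{proof}
Suppose there is one, and take $\Lambda$ and $\bm u$ from Lemma \ref{lm:split}. We have $k\|\bm u\|_2^2 \le \langle\bm u,\bm 1\rangle^2$, so $\bm u$ is a multiple of $\bm 1$. Call $\bm a \in \mathbb R^k$ \emph{symmetric} if $a_i = a_{K-i}$ for all $i$. Then $\bm w-\bm u$ is a symmetric vector in the real span of $\Lambda$. In coordinates given by a basis of $\Lambda$, symmetry is a system of linear equations with integer coefficients. Hence $\bm w-\bm u$ is a real linear combination of symmetric vectors in $\Lambda$.

Let $\bm a \in \Lambda$ be symmetric, and let $\bm b = (b_1,\ldots,b_k)$. Since $k \ge 4$, we have $s^{1-k+o(1)} = o(1/q)$. By Property (3) of Lemma \ref{lm:split} and \eqref{eq:third}, there are integers $y_d$ with
\[ y_d = -\langle\bm a,\bm w\rangle-\frac{\langle\bm a,\bm b\rangle+o(1)}{q}. \]
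A convergent sequence of integers is eventually equal to its limit, so $\langle\bm a,\bm b\rangle = 0$. Consequently $\langle\bm w-\bm u,\bm b\rangle = 0$. However, since $K \ge 5$,
\[ \sum_{i=0}^{K-1}(\cos2\alpha_i-\cos4\alpha_i) = 0, \qquad \sum_{i=0}^{K-1}(1-\cos2\alpha_i)(\cos2\alpha_i-\cos4\alpha_i) = -\frac K2, \]
and the terms with $i=0$ vanish. Thus $\langle\bm u,\bm b\rangle = 0$ and $\langle\bm w,\bm b\rangle \ne 0$, a contradiction.
\end{proof}

When $\kappa<k$, the vector $\bm w-\bm u$ need not be symmetric, and we need a constraint on every element of $\Lambda$. It comes from the following two theorems.

\smallskip
\noindent\emph{Schmidt's subspace theorem} \cite{Sch}. Let $L_1,\ldots,L_m$ be linearly independent linear forms in $m$ variables with real algebraic coefficients, and let $\varepsilon>0$. The non-zero $\bm x \in \mathbb Z^m$ with $\prod_r|L_r(\bm x)| \le \|\bm x\|_\infty^{-\varepsilon}$ lie in finitely many proper subspaces of $\mathbb Q^m$.

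\smallskip
\noindent\emph{Siegel's theorem} \cite{Sie} (see also \cite{CZ}). An absolutely irreducible affine curve over $\mathbb Q$ with infinitely many integer points has at most two places at infinity over $\overline{\mathbb Q}$.

\smallskip
In the next proof, we choose linear forms according to their order of vanishing. This technique is due to Faltings and W\"ustholz \cite{FW} and to Corvaja and Zannier \cite{CZ}.

\begin{lemma}\label{lm:dio}
Let $\nu>9/2$, and let $p(t) = p_0+p_1t+\cdots$ be a polynomial with real algebraic coefficients. Suppose there is a sequence of integer pairs $(q,y)$ with $q \to \infty$ and
\[ y = s\,p(1/s)+O(s^{1-\nu}), \qquad s = \sqrt q. \]
Then $p_1$ has degree at most two over $\mathbb Q$.
\end{lemma}

\begin{proof}
We first show that infinitely many of the pairs lie on one curve. Let $N$ be a large even integer. Let $W$ be the span, over the real algebraic numbers, of the monomials $Q^iY^j$ with $2i+j \le N$. Its dimension is $m = (N/2+1)^2$. For $F \in W$, define the polynomial
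\[ \widetilde F(T,Z) = T^N F\left(\frac{1}{T^2},\frac{p(T)+Z}{T}\right). \]
The map $F \mapsto \widetilde F$ is linear and injective. Give $T^iZ^j$ the weight $i+\nu j$, and order these monomials by weight, breaking ties arbitrarily. Gaussian elimination produces a basis $F_1,\ldots,F_m$ of $W$ for which the lowest monomials of $\widetilde F_1,\ldots,\widetilde F_m$ are distinct. Let their weights be $v_1 \le \cdots \le v_m$.

At most $(v+1+\nu)^2/(2\nu)$ monomials have weight at most $v$, so $v_r \ge \sqrt{2\nu r}-1-\nu$. Since $2\nu>9$, we may fix $N$ so large that
\[ \frac1m\sum_{r=1}^m v_r \ge \frac23\sqrt{2\nu m}-1-\nu \ge \frac{\sqrt{2\nu}}{3}N-1-\nu \ge N+1. \]
For each pair $(q,y)$, put $t = 1/s$ and $z = ty-p(t) = O(t^\nu)$. Then $F_r(q,y) = s^N\widetilde F_r(t,z) = O(s^{N-v_r})$, and so
\[ \prod_{r=1}^m|F_r(q,y)| = O(s^{-m}). \]
The $F_r(q,y)$ are independent linear forms in the non-zero integer vector $\bm x = (q^iy^j)_{2i+j\le N}$, and $\|\bm x\|_\infty = O(s^N)$. By the subspace theorem with $\varepsilon = m/(2N)$, infinitely many of these vectors lie in a single rational hyperplane. Thus infinitely many of the pairs lie on a plane curve $C$ that is irreducible over $\mathbb Q$. This curve is absolutely irreducible, since otherwise its rational points would lie in the finite intersection of its conjugate components. By Siegel's theorem, $C$ has at most two places at infinity.

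The equation of $C$ involves $Y$, because $q$ is unbounded. For large real $Q$, its solutions $Y$ are given by finitely many convergent Puiseux series in $Q^{-1/e}$ with algebraic coefficients, where $e$ is a positive integer and $Q^{1/e}>0$. Infinitely many of our pairs belong to the same series. Since $y-p_0\sqrt q-p_1 \to 0$, the constant term of that series is $p_1$. Applying an automorphism of $\overline{\mathbb Q}$ to the coefficients gives another Puiseux solution, so every conjugate of $p_1$ is the constant term of some solution.

Each solution determines a place of $C$ at infinity. Two solutions determine the same place only if they differ by a substitution $Q^{1/e} \mapsto \zeta Q^{1/e}$ with $\zeta^e=1$, and this leaves the constant term unchanged. Hence $p_1$ has at most two conjugates.
\end{proof}

\begin{lemma}\label{lm:large}
Suppose that $\varphi(K)>4$ and $9/2<\kappa\le k$. If a $\kappa$-tight sequence of $(d,k)$-graphs exists, then
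\[ \kappa\left[\frac1k+\frac{1}{2K}\left(1-\frac{4}{\varphi(K)}\right)\right] \le 1. \]
\end{lemma}

\begin{proof}
Take $\Lambda$ and $\bm u$ from Lemma \ref{lm:split}, and fix $\nu$ with $9/2<\nu<\kappa$. Given $\bm a \in \Lambda$, let $p$ be the Taylor polynomial of order $k$ of $\sum_i a_ig_i(t)$. By Property (3) of Lemma \ref{lm:split}, it satisfies the hypothesis of Lemma \ref{lm:dio}. By \eqref{eq:first}, its linear coefficient is $-\langle\bm a,\bm w\rangle$. Thus $\langle\bm a,\bm w\rangle$ has degree at most two for every $\bm a \in \Lambda$.

Let $\mathbb L$ be the subfield of $\mathbb F = \mathbb Q(\cos(2\pi/K))$ generated by these numbers. By the primitive element theorem, $\mathbb L$ is generated by one integer combination of them, and this combination again has the form $\langle\bm a,\bm w\rangle$ with $\bm a \in \Lambda$. Hence $[\mathbb L:\mathbb Q] \le 2$, and the group $H = \operatorname{Gal}(\mathbb F/\mathbb L)$ has order $r \ge \varphi(K)/4>1$. Letting $H$ act on vectors entrywise, define
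\[ \bm h = \bm w-\frac1r\sum_{\sigma\in H}\sigma(\bm w). \]
For $\bm a \in \Lambda$ and $\sigma \in H$, we have $\langle\bm a,\sigma(\bm w)\rangle = \sigma(\langle\bm a,\bm w\rangle) = \langle\bm a,\bm w\rangle$. So $\bm h$ is orthogonal to $\Lambda$, and therefore to $\bm w-\bm u$.

The vectors $\sigma(\bm w)$ have entries $(1-\cos2j\alpha_i)/K$, where $j$ runs over $r$ distinct classes of $(\mathbb Z/K\mathbb Z)^\times/\{\pm1\}$, including the class of $1$. These expressions vanish at $i=0$, so we may compute inner products by summing over $0 \le i \le K-1$. On that range, the $r$ vectors $(\cos2j\alpha_i)_i$ are orthogonal to each other and to the constants, and each has squared norm $K/2$. This gives
\[ \langle\bm h,\bm 1\rangle = 0 \qquad \text{and} \qquad \langle\bm h,\bm u\rangle = \langle\bm h,\bm w\rangle = \|\bm h\|_2^2 = \frac{1}{2K}\left(1-\frac1r\right)>0. \]
In particular $\bm u \ne \bm 0$, so $\lambda = \langle\bm u,\bm 1\rangle$ lies in $(0,1]$. Projecting $\bm u$ onto $\bm 1$ and $\bm h$, and using Property (2) of Lemma \ref{lm:split}, we find that
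\[ \frac{\lambda^2}{\kappa} \ge \|\bm u\|_2^2 \ge \frac{\lambda^2}{k}+\|\bm h\|_2^2 \ge \lambda^2\left[\frac1k+\frac{1}{2K}\left(1-\frac{4}{\varphi(K)}\right)\right]. \qedhere \]
\end{proof}

It remains to combine the lemmas. For each $k \ge 3$, there is a $\gamma_k>0$ such that $\delta \ge M^{\gamma_k}$ for all $(d,k)$-graphs with $d$ large. For $k=3$, Proposition \ref{prop:three} allows $\gamma_3 = 1/7$. If no such exponent existed for some $k \ge 4$, there would be a sequence with $\delta \le M^{o(1)}$. Since $\mu \le \delta^2$, it would be $k$-tight, contradicting Lemma \ref{lm:small}.

Now suppose that $\varphi = \varphi(K) \ge 10$, and let $\gamma = 1/3-3/\varphi \ge 1/30$. Assume that there is a sequence of $(d,k)$-graphs with $\delta<M^\gamma$. Then $\delta = o(s^k)$, and Lemma \ref{lm:prop} gives $\mu = O(q^{1+\gamma k})$. Since $k \ge \varphi$, the sequence is $\kappa$-tight with
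\[ \kappa = k-1-\gamma k \ge \frac{2k}{3}\left(1+\frac3\varphi\right)>\frac92. \]
Using $k/K \ge 1-1/\varphi$, we obtain
\[ \kappa\left[\frac1k+\frac{1}{2K}\left(1-\frac4\varphi\right)\right] \ge \left(1+\frac3\varphi\right)\left(1-\frac{5}{3\varphi}\right) = 1+\frac{4}{3\varphi}-\frac{5}{\varphi^2}>1, \]
contradicting Lemma \ref{lm:large}. Hence $\delta \ge M^\gamma$ for all large $d$.

Only finitely many $k\ge 3$ have $\varphi(k+1)<10$. Taking $c$ to be the minimum of $1/30$ and the exponents $\gamma_k$ for these $k$ proves Theorem \ref{thm:main}.

{\small
\begin{thebibliography}{99}

\bibitem{BI73}
E.~Bannai and T.~Ito.
On finite Moore graphs.
\emph{J. Fac. Sci. Univ. Tokyo Sect. IA Math.}, 20:191--208, 1973.

\bibitem{BI81}
E.~Bannai and T.~Ito.
Regular graphs with excess one.
\emph{Discrete Math.}, 37:147--158, 1981.

\bibitem{BB}
J.-C. Bermond and B.~Bollob\'as.
The diameter of graphs: a survey.
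\emph{Congr. Numer.}, 32:3--27, 1981.

\bibitem{CK}
W.~Cames van Batenburg and S.~Korsky.
Asymptotically attaining the Moore bound.
arXiv:2608.03965, 2026.

\bibitem{CZ}
P.~Corvaja and U.~Zannier.
A subspace theorem approach to integral points on curves.
\emph{C. R. Math. Acad. Sci. Paris}, 334:267--271, 2002.

\bibitem{Dam}
R.~M. Damerell.
On Moore graphs.
\emph{Proc. Cambridge Philos. Soc.}, 74:227--236, 1973.

\bibitem{DP}
C.~Delorme and G.~Pineda-Villavicencio.
On graphs with cyclic defect or excess.
arXiv:1010.5841, 2010.

\bibitem{FW}
G.~Faltings and G.~W\"ustholz.
Diophantine approximations on projective spaces.
\emph{Invent. Math.}, 116:109--138, 1994.

\bibitem{Fek}
M.~Fekete.
\"Uber die Verteilung der Wurzeln bei gewissen algebraischen Gleichungen mit ganzzahligen Koeffizienten.
\emph{Math. Z.}, 17:228--249, 1923.

\bibitem{FMP}
R.~Feria-Pur\'on, M.~Miller, and G.~Pineda-Villavicencio.
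On graphs of defect at most 2.
arXiv:1010.5658, 2010.

\bibitem{FJ}
S.~Filipovski and R.~Jajcay.
On a problem of Bermond and Bollob\'as.
arXiv:1803.07501, 2018.

\bibitem{FU}
E.~Frankel and J.~Urschel.
On the Frobenius norm of the inverse of a non-negative matrix.
arXiv preprint, 2024. Published in \emph{Linear Algebra Appl.}

\bibitem{Garbe}
F.~Garbe.
An improved Moore bound for girths seven and eleven.
arXiv:2611.26037, 2026.

\bibitem{HS}
A.~J. Hoffman and R.~R. Singleton.
On Moore graphs with diameters 2 and 3.
\emph{IBM J. Res. Develop.}, 4:497--504, 1960.

\bibitem{MS}
M.~Miller and J.~\v{S}ir\'a\v{n}.
Moore graphs and beyond: a survey of the degree/diameter problem.
\emph{Electron. J. Combin.}, Dynamic Survey DS14, second edition, 2013.

\bibitem{Sch}
W.~M. Schmidt.
\emph{Diophantine Approximation}.
Lecture Notes in Mathematics 785. Springer, 1980.

\bibitem{Sie}
C.~L. Siegel.
\"Uber einige Anwendungen diophantischer Approximationen.
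\emph{Abh. Preuss. Akad. Wiss. Phys.-Math. Kl.}, no.~1, 1929.

\end{thebibliography}
}

\end{document}
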